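# Khovanov homology detects arbitrarily large stabilization distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hayden constructed exotic pairs of surfaces in $B^4$, of each positive genus, that universal Khovanov homology distinguishes after one internal stabilization. We prove this for any number of stabilizations, in every genus including zero, for arbitrarily large finite families, and over every field. We also show that every finite ultrametric space with integer distances is realized exactly by the stabilization distances between exotic minimal genus Seifert surfaces of a knot. As a consequence, the torsion order of Bar-Natan homology is unbounded over every field. The proofs use no Floer theory, gauge theory or computer calculation.

## 1. Introduction

Unless stated otherwise, surfaces in $B^4$ are smooth, connected, oriented and properly embedded, and their isotopies are rel boundary. A Seifert surface is regarded as a surface in $B^4$ by pushing in its interior. Two surfaces are *exotic* if they are topologically but not smoothly isotopic.

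A *stabilization* is oriented surgery along an embedded, possibly knotted, 3-dimensional 1-handle. For surfaces with the same boundary and genus, the *stabilization distance* $d(S,S')$ is the least $n$ such that some $n$-fold stabilizations of $S$ and $S'$ are smoothly isotopic.

### Previous results

* Hayden [Ha] found, for each $g\ge1$, exotic pairs of genus $g$ whose maps on Bar-Natan homology over $\mathbb F_2[H]$ remain distinct after **one** stabilization. Guth, Hayden, Kang and Park [GHKP] found a pair of disks, not topologically isotopic, whose maps have the same property. Sullivan [Su] extended Hayden's result to other 4-manifolds. I know of no Khovanov-theoretic example of exotic surfaces surviving two stabilizations.
* Using knot Floer homology, Guth [Gu] found exotic disks at arbitrarily large stabilization distance; see also [GHKP]. Auckly [Au] gave closed examples in other 4-manifolds.
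* Hayden, Kim, Miller, Park and Sundberg [HKMPS] found exotic pairs of minimal genus Seifert surfaces, that is, topologically isotopic ones with $d\ge1$.
* Distinguishing surfaces after $n$ stabilizations by Bar-Natan homology requires $H$-torsion of order greater than $n$. The Manolescu–Marengon knot [MM] has torsion order 3 over $\mathbb Q$. The largest value I know in the literature is 4, computed by Schütz [Sc].

### New results

**Theorem A.** *For all integers $g\ge0$, $n\ge0$ and $N\ge2$, there is a knot $K$ of slice genus $g$ bounding genus-$g$ surfaces $F_1,\dots,F_N\subset B^4$ with the following property. For every $0\le j\le n$, the $j$-fold stabilizations of the $F_i$ are pairwise exotic. For every field $\Bbbk$, their classes in Bar-Natan homology over $\Bbbk[H]$, reduced or unreduced, are linearly independent over $\Bbbk$.*

In particular, the stabilized surfaces induce distinct maps on universal Khovanov homology, even up to sign. Hayden's theorem is contained in the case $g\ge1$, $n=1$, $N=2$. The existence of exotic disks at large distance is due to Guth; the new content of Theorem A is that Khovanov homology detects such distances.

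The next statement mentions no invariant. To my knowledge, even the existence of exotic minimal genus Seifert surfaces at arbitrarily large distance was not known by any method.

**Theorem B.** *Let $(M,\rho)$ be a finite metric space with integer distances that satisfies the ultrametric inequality $\rho(x,z)\le\max\{\rho(x,y),\rho(y,z)\}$. Then there is a knot $J$ with Seifert surfaces $S_x$, $x\in M$, such that:*

* *each $S_x$ realizes the slice genus of $J$;*
* *the $S_x$ are all topologically isotopic in $B^4$;*
* *$d(S_x,S_y)=\rho(x,y)$ for all $x,y\in M$.*

This is optimal, because $d$ always satisfies the ultrametric inequality on Seifert surfaces of equal genus; see (T2) below.

**Theorem C.** *For every $n$ there is a slice knot with trivial Alexander polynomial whose Bar-Natan homology, reduced or unreduced and over every field, contains an $H$-torsion element not killed by $H^n$. Hence there is no bound on the page at which the Bar-Natan spectral sequence of a knot collapses, over any fixed field. The same holds for the Lee spectral sequence over $\mathbb Q$.*

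The genus in Theorem B depends on $M$. We make no claim about Wall's problem for closed 4-manifolds.

### Method and credits

We insert many full twists into a link. Its Bar-Natan homology in homological degree zero then splits according to the components of the superlevel sets of a function on a finite graph (§3). This rests on Rozansky's idea that high powers of the full twist approximate a bar resolution [Ro], developed in [Wi, MMSW]. We prove what we need of it. The resulting description is in the spirit of the Bar-Natan skein module [AF].

We then build a function with two maxima separated by a deep valley (§4). This carries out Hayden's proposal to interlock handles so that a stabilization cannot be reused. The two maxima correspond to the two halves of a closed surface, as in [HKMPS].

Finally, we find topologically isotopic disks inside the resulting surfaces (§5). For this we perform the summand-swapping construction of [JZ, GHKP] inside a solid torus, and then re-embed the solid torus.

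## 2. Background

Fix a field $\Bbbk$ and let $A=\Bbbk[H,X]/(X^2-HX)$, where $H$ and $X$ have quantum degree $-2$. Let $C(L)$ be the Bar-Natan complex of an oriented link $L$, and let $BN^{i,q}(L)$ be its homology [BN, Kh]. The homology of the unknot is $A$, generated in bidegree $(0,1)$.

A basepoint makes $C(L)$ a complex of $A$-modules. The reduced complex is $C(L)/XC(L)$, up to a grading shift. Multiplication by $X-H$ on $C(L)$ factors through the reduced complex.

We use four standard facts.

**(B1)** An oriented cobordism $Z$ induces a $\Bbbk[H]$-linear map $Z_*$ of bidegree $(0,\chi(Z))$. It is functorial and isotopy invariant up to sign [BN]. In particular, a possibly disconnected surface $S\subset B^4$ has a class $\langle S\rangle\in BN^{0,\chi(S)}(\partial S)$, defined up to sign.

**(B2)** If $Z$ is a connected cobordism between based knots, then $Z_*X=XZ_*$ or $Z_*X=(H-X)Z_*$. This is the usual dot-sliding argument: moving a dot through a crossing replaces $X$ by $H-X$ up to homotopy [Al, LS].

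**(B3)** If $S$ is bounded by a knot and $S'$ is a stabilization of $S$, then $\langle S'\rangle=\pm(2X-H)\langle S\rangle$ [LS, Proposition 6.11].

**(B4)** If $S$ is bounded by a knot, then $u\langle S\rangle\ne0$ for every nonzero $u\in A$. Indeed, after inverting $H$, the homology is free over $\Bbbk[H^{\pm1}]$ on two canonical generators, on which $X$ acts by $0$ and by $H$. Both coefficients of $\langle S\rangle$ are nonzero. See [Ra, §4], and [MTV] for general fields.

We also use two topological facts.

**(T1)** Two slice disks for the same knot, each with complement of fundamental group $\mathbb Z$, are topologically ambiently isotopic rel boundary [CP, Theorem 1.2].

**(T2)** If $\pi_1(B^4\setminus S)\cong\mathbb Z$, then every stabilization of $S$ is smoothly isotopic to the trivial one, whose complement again has group $\mathbb Z$. The reason is that the core of the handle is homotopic, hence isotopic, to a trivial arc; see [Bo] and [BS, §2.1].

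Fact (T2) applies to every Seifert surface. Iterated stabilizations of Seifert surfaces are therefore unique up to isotopy, which gives the ultrametric inequality for $d$.

## 3. Links with many full twists

A *box* for an oriented link $L$ is an orientation-preserving embedding of $D^2\times[0,1]$ that meets $L$ in $2s>0$ vertical strands. We require the strands to lie over points of a line in $D^2$, with alternating orientations.

For a crossingless matching $a$ of $2s$ points, we also write $a$ for the corresponding tangle of $s$ cups, and $\bar a$ for its reflection, a tangle of $s$ caps. Products of tangles are read from top to bottom. Each tangle $a\bar b$ is compatible with the alternating orientations.

Let $L$ have finitely many disjoint boxes, the $i$-th with $2s_i$ strands, and a basepoint outside them. Put $\sigma=\sum s_i$.

* A *state* $\mathbf a=(a_i)$ is a choice of crossingless matching for each box. Two states are *adjacent* if they differ in exactly one box.
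* $L_{\mathbf a,\mathbf b}$ is the oriented link obtained by putting $a_i\bar b_i$ in the $i$-th box, for all $i$.
* $L(k)$ is obtained by putting $k$ right-handed full twists in every box.
* A Seifert surface $S$ of $L$ has *type* $\mathbf a$ if it meets the $i$-th box in $a_i\times[0,1]$, where $a_i$ is drawn by disjoint arcs on one side of the line. Twisting then gives a Seifert surface $S(k)$ of $L(k)$.

Given an integer-valued function $w$ on states, let $\Gamma_q$ be the adjacency graph on the set $\{\mathbf a: w(\mathbf a)\ge q\}$.

**Proposition 3.1.** *There is $k_0$, depending only on $L$ and its boxes, such that the following holds for all $k\ge k_0$. Suppose that for all states $\mathbf a,\mathbf b$:*

1. *$BN^{i,*}(L_{\mathbf a,\mathbf b})=0$ for $i>0$;*
2. *$BN^{0,q}(L_{\mathbf a,\mathbf a})=0$ for $q>w(\mathbf a)+\sigma$.*

*Then $BN^{i,*}(L(k))=0$ for $i>0$, and for each $q$ there is a decomposition*
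$$BN^{0,q}(L(k))=\bigoplus_{\Lambda\in\pi_0(\Gamma_q)}M^q_\Lambda .$$
*Moreover, suppose that $S$ has type $\mathbf a$, that $u\in A$ is homogeneous, and that $u\langle S(k)\rangle$ is nonzero of quantum degree $q$. Then $\mathbf a\in\Gamma_q$, and $u\langle S(k)\rangle\in M^q_\Lambda$ for the component $\Lambda$ containing $\mathbf a$.*

For the proof we use bounded-above complexes in Bar-Natan's category of crossingless tangles and dotted cobordisms over $\mathbb Z[H]$. An oriented tangle stands for its complex, normalized so that isotopic tangles have homotopy equivalent complexes.

Let $\operatorname{top}(Y)$ be the infimum of the integers $t$ such that $Y$ is homotopy equivalent to a complex supported in homological degrees $\le t$. This quantity is subadditive under planar composition. For a finite iterated extension of complexes, it is at most the maximum over the pieces.

Fix $s$, and let $\mathbb 1$ be the identity tangle on $2s$ strands. Set
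$$\Theta=\bigoplus_a q^{-s}\,a\bar a ,$$
where $q^{-s}$ lowers quantum degree by $s$. Let $\mu\colon\Theta\to\mathbb 1$ be the degree-zero map given on each summand by the $s$ saddles that join each cup to its reflected cap. Form the complexes
$$P=[\cdots\to\Theta^3\to\Theta^2\to\Theta],\qquad Q=[\cdots\to\Theta^2\to\Theta\to\mathbb 1].$$
In both, the last term is in homological degree zero. The differential is the alternating sum of the maps that apply $\mu$ to one factor. Thus $Q$ is the cone of $\mu\colon P\to\mathbb 1$.

**Lemma 3.2.** *Let $\Phi$ be the right-handed full twist on $2s$ alternately oriented strands. Then $\operatorname{top}(\Phi^kP)\le0$ for all $k\ge0$, and $\operatorname{top}(\Phi^kQ)\to-\infty$ as $k\to\infty$.*

*Proof.* The tangle $\Phi^ka$ is isotopic to $a$, so $\operatorname{top}(\Phi^k\Theta^j)\le0$ for $j\ge1$. Since $\Phi^k$ is bounded, its product with a sufficiently distant tail of $P$ is supported in negative degrees. The first claim follows.

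Next, $\bar aQ$ is contractible for every matching $a$. The map $\bar a\Theta\to\bar a$ has a section, given by the births of the $s$ circles of $\bar aa$. This section, extended by the identity of $\Theta^j$, defines maps $\bar a\Theta^j\to\bar a\Theta^{j+1}$ that form a contracting homotopy.

For a crossingless $(2s,2s)$-tangle $t$ without circles, put $\tau_k(t)=\operatorname{top}(\Phi^k\,t\,Q)$. There are finitely many such $t$. We prove that $\tau_k(t)\to-\infty$ by induction on the number $2j$ of through strands of $t$.

If $j=0$, then $t=b\bar a$ and $\tau_k(t)=-\infty$.

If $j>0$, write $t=t_1t_2$, where $t_1$ has no caps, $t_2$ has no cups, and they meet in $2j$ points. Then $\Phi t$ is isotopic to $t_1\Phi't_2$, where $\Phi'$ is the full twist on $2j$ alternately oriented strands.

The diagram of $\Phi'$ has $2j^2$ negative crossings and $2j(j-1)$ positive crossings. Its all-zero resolution is the identity tangle, in degree $-2j^2\le-2$. Every other resolution has fewer than $2j$ through strands and has degree at most $2s^2$. Replacing closed circles by direct sums, we get
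$$\tau_k(t)\le\max\Big\{\tau_{k-1}(t)-2,\ \ 2s^2+\max_{t'}\tau_{k-1}(t')\Big\},$$
where $t'$ ranges over the tangles with fewer through strands than $t$. The second entry tends to $-\infty$ by induction, so $\tau_k(t)$ does too. Taking $t=\mathbb 1$ proves the lemma. ∎

*Proof of Proposition 3.1.* Choose a diagram in which the boxes are standard and no strand passes over or under them. Let $p$ be the number of crossings outside the boxes. Choose $k_0$ so that, for each box,
$$\operatorname{top}(\Phi^kQ)\le-p-2\qquad\text{for all }k\ge k_0 .$$
Since $\Phi^kQ$ is the cone of $\Phi^kP\to\Phi^k$, we also have $\operatorname{top}(\Phi^k)\le0$ for these $k$.

Let $Y$ be the complex of $A$-modules obtained by putting $\Phi^kP$ in every box. Applying $\mu$ one box at a time gives a map $Y\to C(L(k))$. At each step the cone has $\operatorname{top}\le-2$. Hence this map is an isomorphism on homology $\mathcal H^i$ for all $i\ge0$.

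Filter $Y$ by the total homological degree coming from the copies of $P$. This filtration is finite in each homological degree. Let $Y_j$ be the piece where that total degree is $-j$, with its internal grading and differential. It is a direct sum of $q$-shifted complexes of links, each isotopic to the split union of some $L_{\mathbf a,\mathbf b}$ with an unlink.

By hypothesis 1, $\mathcal H^i(Y_j)=0$ for $i>0$. Therefore $\mathcal H^i(Y)=0$ for $i>0$, and there is an exact sequence
$$\mathcal H^0(Y_1)\xrightarrow{\ \partial\ }\bigoplus_{\mathbf a}q^{-\sigma}BN^{0,*}(L_{\mathbf a,\mathbf a})\xrightarrow{\ \sum\mu_{\mathbf a}\ }BN^{0,*}(L(k))\longrightarrow0. \tag{1}$$
Here $\mu_{\mathbf a}$ is the $A$-linear map induced by the saddles $\Phi^ka_i\bar a_i\to\Phi^k$.

A summand of $Y_1$ has a term $a\bar a\,b\bar b$ of $\Theta^2$ in one box, and a term $c\bar c$ of $\Theta$ in each other box. So $\partial$ maps it into the summands indexed by two states that are equal or adjacent.

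Now restrict (1) to quantum degree $q$. By hypothesis 2, the summands with $\mathbf a\notin\Gamma_q$ vanish. Each summand of the source therefore maps into the summands belonging to a single component of $\Gamma_q$. So the cokernel splits over the components. The summand $M^q_\Lambda$ is the sum of the degree-$q$ images of the $\mu_{\mathbf a}$ with $\mathbf a\in\Lambda$.

Finally, let $S$ have type $\mathbf a$. Cut the bands $a_i\times[0,1]$ just below the twists. This presents $S(k)$ as a surface followed by the saddles defining $\mu_{\mathbf a}$. So $\langle S(k)\rangle$ and its multiples by elements of $A$ lie in the image of $\mu_{\mathbf a}$. ∎

**Corollary 3.3.** *Let $L$ be the closure of $\ell$ right-handed full twists on $2s$ strands, with $s$ strands oriented each way. For $\ell$ sufficiently large, independently of the field, $BN^{i,*}(L)=0$ for $i>0$ and $BN^{0,q}(L)=0$ for $q>0$.*

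*Proof.* The components can be permuted by isotopy, so we may assume that the orientations alternate. Apply the proposition to the braid closure of a single box. Every state link $L_{a,b}$ is an unlink, and $L_{a,a}$ has $s$ components. So we may take $w=0$. ∎

## 4. The building block

Fix $m\ge2$. Call the two classes of vertices of the complete bipartite graph $K_{m,m}$ *left* and *right*.

### 4.1. Surfaces in a handlebody

Build an orientable handlebody $V$ from a ball $B_v$ for each vertex, a ball $B_e$ for each edge, and a 1-handle joining $B_v$ to $B_e$ whenever $v$ is an endpoint of $e$. Call these $2m^2$ handles *tubes*. We colour $\partial V$ black and white as follows.

**At a vertex $v$.** Place the $m$ attaching disks along the equator of $\partial B_v$. Mark four points NW, NE, SW, SE on the boundary of each. Using arcs parallel to the equator, join NE and SE of each disk to NW and SW, respectively, of the next disk to the east.

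These arcs cut the complement of the attaching disks into two polar disks and $m$ rectangles. If $v$ is a left vertex, colour the polar disks black and the rectangles white. If $v$ is a right vertex, do the opposite.

**Along an edge $e$.** The union of $B_e$ and its two tubes is a solid cylinder. Draw four parallel lines along its side, and colour the four resulting strips alternately black and white. Attach the two ends so that the colours match.

Let $R$ be the black surface and let $c=\partial R$, with the boundary orientation. The four strands of $c$ on a tube have alternating orientations.

Each tube has two crossingless matchings, which we draw as chords of its cross-section. Using the compass directions on the adjacent ball $B_v$, call $\{\mathrm{NW\,NE},\ \mathrm{SW\,SE}\}$ *horizontal* and $\{\mathrm{NW\,SW},\ \mathrm{NE\,SE}\}$ *vertical*. Because the colours match, the four lines along an edge carry the horizontal matching at one end to the vertical matching at the other.

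A state $\mathbf a$ chooses a matching for each tube. Its chords close up the arcs of $c$ on the spheres $\partial B_v$ and $\partial B_e$ into oriented circles. Let $|\mathbf a|$ be the total number of circles.

Span these circles by disjoint disks in the balls, and join the disks by the rectangles (chord)$\,\times[0,1]$ in the tubes. This gives a properly embedded, oriented, possibly disconnected surface $N_{\mathbf a}\subset V$ with
$$\partial N_{\mathbf a}=c,\qquad \chi(N_{\mathbf a})=|\mathbf a|-4m^2 .$$

Call a vertex or an edge *full* if all of its tubes are horizontal. Let $x$, $y$ and $z$ be the numbers of full left vertices, full right vertices and full edges. Put
$$f(\mathbf a)=x+y-z .$$
Let $\mathbf a_+$ be the state that is horizontal exactly on the tubes at left vertices. Let $\mathbf a_-$ be the state that is horizontal exactly on the tubes at right vertices.

**Lemma 4.1.**

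1. *$|\mathbf a|=3m^2+2f(\mathbf a)$.*
2. *$f\le m$, and $f(\mathbf a_\pm)=m$.*
3. *Every path of adjacent states from $\mathbf a_+$ to $\mathbf a_-$ contains a state with $f\le1$.*
4. *Some such path has $f\ge1$ throughout.*

*Proof.* (1) If $j\ge1$ tubes at $v$ are vertical, then $\partial B_v$ carries $j$ circles. If $v$ is full, it carries two. So the vertex spheres carry $2(x+y)$ circles, plus one for each vertical tube.

The sphere $\partial B_e$ carries two circles if exactly one tube of $e$ is horizontal, and one circle otherwise. Add to this the number of vertical tubes of $e$. The result is $1$ if $e$ is full and $3$ otherwise. Summing gives $|\mathbf a|=2(x+y)+3m^2-2z$.

(2) An edge between two full vertices is full, so $z\ge xy$. Hence
$$f\le x+y-xy=1-(x-1)(y-1)\le m .$$
For $\mathbf a_+$ and $\mathbf a_-$, the triple $(x,y,z)$ is $(m,0,0)$ and $(0,m,0)$ respectively.

(3) Along the path, $x-y$ goes from $m$ to $-m$ in steps of size at most one. At a state with $x=y$ we have $f\le1-(x-1)^2\le1$.

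(4) Fix an edge $e$, with left endpoint $v$ and right endpoint $v'$. Starting from $\mathbf a_+$, change one tube at a time in the following order.

* Make vertical all tubes at left vertices other than $v$.
* Make horizontal all tubes at $v'$, ending with the tube of $e$.
* Make vertical all tubes at $v$, starting with the tube of $e$.
* Make horizontal all remaining tubes at right vertices.

In the first stage $f$ decreases to $1$. It equals $1$ throughout the next two stages, and increases to $m$ in the last. ∎

**Lemma 4.2.** *Let $\mathbf a,\mathbf b$ be adjacent states with $f(\mathbf b)\ge f(\mathbf a)$. Then $N_{\mathbf b}$ is obtained from $N_{\mathbf a}$ by isotopy rel boundary in $V$ and at most one compression.*

*Proof.* The matching in one tube changes by a band move along an arc $\alpha$ joining its two chords. This changes the number of circles on each of the two adjacent spheres by $\pm1$. Since $|\mathbf b|\ge|\mathbf a|$, a circle splits on at least one of them.

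In that ball, both ends of $\alpha$ lie on the same disk of $N_{\mathbf a}$. The disks cut the ball into balls. So $\alpha$ and an arc in that disk cobound a disk whose interior misses $N_{\mathbf a}$. Push $N_{\mathbf a}$ across it, and then through the tube along $\alpha\times[0,1]$.

This isotopy splits a disk in the first ball, changes the matching in the tube, and adds a band along $\alpha$ in the second ball. If this band joins different disks, then all the pieces are again disks. Otherwise it creates an annulus. The same argument in the second ball then supplies a compressing disk for the annulus, and we compress it into two disks.

A system of disjoint disks in a ball is determined up to isotopy by its boundary. So the result is $N_{\mathbf b}$. ∎

### 4.2. An unknotted arc

Each of the two black strips along an edge $e$ runs from a polar disk at the left endpoint to a rectangle at the right endpoint. Choose the strip that ends on the rectangle to the east of the attaching disk of $e$. Let $\beta_e\subset\partial B_e$ be a short segment of this strip, and call it a *gap band*. It is a band attached to $c$ along two opposite sides.

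Each black rectangle meets two black strips, exactly one of which contains a gap band. Consequently
$$R'=\overline{R\setminus\textstyle\bigcup_e\beta_e}$$
is a union of $2m$ disjoint disks, each containing one black polar disk.

Let $W=D^2\times[0,1]$, with $D^2$ the unit disk in $\mathbb C$. Define
$$\gamma_0=\{0\}\times[0,1],\qquad I_*=\{\tfrac12\}\times[0,1],\qquad \Delta_0=[\tfrac12,1]\times[0,1].$$

Embed $V$ in the interior of $W\setminus\Delta_0$ so that it meets the axis $\gamma_0$ in one short unknotted arc in each $B_e$, and nowhere else. This arc enters through the chosen black strip just before $\beta_e$, passes just beneath $\beta_e$, and leaves through the strip just after it. To obtain such an embedding, thread the balls $B_e$ on the axis and route the rest of $V$ away from the axis.

Remove from $V$ small half-balls containing these arcs and missing $c$. We take all the surfaces $N_{\mathbf a}$, and the moves of Lemma 4.2, in the resulting copy of $V$. They then miss $\gamma_0$.

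Join each of the $2m$ disks of $R'$ to $I_*$ by a *connecting band*, compatibly with orientations. Attach these bands to $c$ on the spheres of left vertices. Apart from their ends, choose them disjoint from $V$, from $\Delta_0$, from $\gamma_0$ and from each other.

Let $T\subset W\setminus\gamma_0$ be the resulting band sum of $I_*$ with $\partial R'$. It is an arc with the same endpoints as $I_*$. Define
$$G_{\mathbf a}=N_{\mathbf a}\cup(\text{gap bands})\cup(\text{connecting bands}).$$
This is an embedded oriented surface in $W\setminus\gamma_0$ whose boundary, as a chain, is $T-I_*$.

Put a four-strand box around the middle of each tube, and a two-strand box around the middle of each connecting band. All boxes miss $\gamma_0$. A two-strand box has only one matching, so the states are the same as in §4.1.

**Lemma 4.3.**

1. *The arc $T$ is isotopic to $I_*$ in $W$, rel a neighbourhood of $\partial W$. This remains true after inserting full twists in the boxes.*
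2. *Each tangle $T_{\mathbf a,\mathbf b}$ is isotopic in $W\setminus\gamma_0$ to the union of $I_*$ with circles that bound disjoint disks in $W\setminus\Delta_0$. Each disk meets $\gamma_0$ transversely at most once, and the signs of these intersections sum to zero.*
3. *If $\mathbf a=\mathbf b$, exactly $|\mathbf a|-m^2$ of these disks miss $\gamma_0$.*

*Proof.* For (1), retract $T$ across the disks of $R'$ and the connecting bands. Inserting twists only re-embeds these disjoint disks and bands.

For (2) and (3), filling the boxes cuts every tube and every connecting band. Retract the resulting stubs. What remains is $I_*$ together with circles on the spheres $\partial B_v$ and $\partial B_e$. The circles on $\partial B_v$ bound disjoint disks in $B_v$, which misses the axis.

Consider $\partial B_e$, and let $p,p'$ be its two intersection points with the axis. Its circles are obtained by closing up $c$ with chords and then doing surgery along $\beta_e$. Before the surgery, $p$ and $p'$ lie in the same complementary region, on opposite sides of $\beta_e$. There are two cases.

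* If $\beta_e$ joins two different circles, they merge. The band does not separate the region, so no circle separates $p$ from $p'$ afterwards.
* If $\beta_e$ joins a circle to itself, that circle is replaced by two circles, each separating $p$ from $p'$. Their linking numbers with the axis are opposite, since the original circle had linking number zero.

In both cases the number of circles not separating $p$ from $p'$ drops by exactly one. Since $\gamma_0\cap B_e$ is unknotted, the circles bound disjoint disks in $B_e$ that meet it once for each separating circle and otherwise miss it. There are $m^2$ edges, so (2) and (3) follow. ∎

## 5. The main construction

Fix $g\ge0$ and positive integers $d_1,\dots,d_r$. For distinct $\epsilon,\epsilon'\in\{+,-\}^r$, set
$$\delta(\epsilon,\epsilon')=\max\{d_i:\epsilon_i\ne\epsilon'_i\}.$$

**Theorem 5.1.** *There are knots $K$ and $J$, a connected cobordism $Z$ from $K$ to $J$, genus-$g$ surfaces $F_\epsilon\subset B^4$ bounded by $K$, and Seifert surfaces $S_\epsilon$ of $J$, indexed by $\epsilon\in\{+,-\}^r$, with the following properties.*

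**(a)** *The $F_\epsilon$ are all topologically isotopic, and their complements have fundamental group $\mathbb Z$.*

**(b)** *$F_\epsilon\cup Z$ is smoothly isotopic to $S_\epsilon$.*

**(c)** *Let $\Bbbk$ be any field, and let $u\in A$ be nonzero and homogeneous of quantum degree $-2n$. Suppose that $\mathcal E\subset\{+,-\}^r$ satisfies $\delta(\epsilon,\epsilon')>n$ for all distinct $\epsilon,\epsilon'\in\mathcal E$. Then the classes $u\langle S_\epsilon\rangle$, $\epsilon\in\mathcal E$, are linearly independent over $\Bbbk$. So are the classes $u\langle F_\epsilon\rangle$, $\epsilon\in\mathcal E$.*

**(d)** *$S_\epsilon$ and $F_\epsilon$ realize the slice genera of $J$ and $K$.*

**(e)** *$d(S_\epsilon,S_{\epsilon'})=\delta(\epsilon,\epsilon')$ for $\epsilon\ne\epsilon'$.*

The rest of this section proves the theorem.

### 5.1. The knot $J$

Let $D^2\times S^1\subset S^3$ be a standard solid torus with its zero framing. Put $\gamma=\{0\}\times S^1$ and $O=\{\frac12\}\times S^1$. The unknot $O$ bounds a disk $\Delta$, formed from $[\frac12,1]\times S^1$ and a meridian disk of the complementary solid torus.

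Let $E$ be the complement of a thin open tubular neighbourhood of $\gamma$. It is a solid torus. Let $h\colon E\to E$ be the diffeomorphism that performs $\ell$ right-handed full twists along a meridian disk of $E$, that is, along a disk spanning $\gamma$. We choose $\ell$ below.

Choose disjoint intervals $I_0,I_1,\dots,I_{4r}\subset S^1$ in cyclic order. For $j\ge1$, parametrize $I_j$ by $[0,1]$, positively if $j$ is odd and negatively if $j$ is even. This identifies $D^2\times I_j$ with $W$, preserving orientation when $j$ is odd. Over the four intervals $I_{4i-3},\dots,I_{4i}$ we use the building block with $m=d_i+1$. Write $m_j$ for the value of $m$ used over $I_j$.

Over $I_0$, in a small ball missing $\gamma$, attach $2g$ *extra bands* to $\Delta$ so as to form a genus-$g$ Seifert surface with connected boundary. Put a two-strand box on each extra band.

For each odd $j$, choose a state $\mathbf a_j$ of the corresponding block. Write $\mathbf a=(\mathbf a_j)$, and define
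$$\Sigma_{\mathbf a}=\Delta\cup(\text{extra bands})\cup\bigcup_{j\text{ odd}}G_{\mathbf a_j}\ \subset E,$$
where $G_{\mathbf a_j}$ is placed in $D^2\times I_j$.

The boundary of $\Sigma_{\mathbf a}$ is a knot $L'$ independent of $\mathbf a$. It is obtained from $O$ by inserting $T$ over each odd interval and doing surgery along the extra bands. The surface $\Sigma_{\mathbf a}$ has no closed components, so it is connected.

Let $L=h(L')$, with the images under $h$ of all the boxes. Then $h(\Sigma_{\mathbf a})$ is a Seifert surface of $L$ of type $\mathbf a$. Here
$$\sigma=2g+\sum_{j\text{ odd}}(4m_j^2+2m_j).$$
Define $w(\mathbf a)=\chi(\Sigma_{\mathbf a})$. Counting disks and bands gives
$$w(\mathbf a)+\sigma=1+\sum_{j\text{ odd}}\big(|\mathbf a_j|-m_j^2\big). \tag{2}$$
Let $w_{\max}$ be the maximum of $w$. By Lemma 4.1(1) and (2),
$$w(\mathbf a)=w_{\max}-2\sum_{j\text{ odd}}\big(m_j-f(\mathbf a_j)\big), \tag{3}$$
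and every term of the sum is nonnegative.

**Lemma 5.2.** *For $\ell$ sufficiently large, $L$ and $w$ satisfy hypotheses 1 and 2 of Proposition 3.1 over every field.*

*Proof.* By Lemma 4.3(2), the components of $L'_{\mathbf a,\mathbf b}$ bound disjoint disks, each meeting $\gamma$ at most once. One of these disks is $\Delta$. Shrinking the disks shows that this link is isotopic in $E$ to a split union of unknots with $2s$ meridians of $\gamma$, where $s\ge0$ and $s$ of the meridians are oriented each way.

Applying $h$, we see that $L_{\mathbf a,\mathbf b}$ is the split union of the same number of unknots with the link of Corollary 3.3. That link is empty if $s=0$. Only finitely many values of $s$ occur, so one choice of $\ell$ makes the corollary apply to all of them. This proves hypothesis 1.

When $\mathbf a=\mathbf b$, the number of split unknots is $w(\mathbf a)+\sigma$, by Lemma 4.3(3) and equation (2). Each split unknot raises the top quantum degree by one. This proves hypothesis 2. ∎

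Fix such an $\ell$, and then fix $k\ge k_0$ as in Proposition 3.1. Set $J=L(k)$, and let $S_{\mathbf a}$ be the twisted copy of $h(\Sigma_{\mathbf a})$.

For $\epsilon\in\{+,-\}^r$, let $\mathbf a(\epsilon)$ be the state that equals $\mathbf a_{\epsilon_i}$ over $I_{4i-3}$ and $\mathbf a_{-\epsilon_i}$ over $I_{4i-1}$, for each $i$. Put $S_\epsilon=S_{\mathbf a(\epsilon)}$. By (3), $\chi(S_\epsilon)=w_{\max}$.

### 5.2. The statements about $S_\epsilon$

**Proof of (c) for $S_\epsilon$.** By (B4), each $u\langle S_\epsilon\rangle$ is nonzero. It has quantum degree $q=w_{\max}-2n$.

Let $\epsilon\ne\epsilon'$ lie in $\mathcal E$, and choose $i$ with $\epsilon_i\ne\epsilon'_i$ and $d_i>n$. Along any path from $\mathbf a(\epsilon)$ to $\mathbf a(\epsilon')$, the state over $I_{4i-3}$ travels between $\mathbf a_+$ and $\mathbf a_-$. By Lemma 4.1(3) and equation (3), the path contains a state with
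$$w\le w_{\max}-2d_i<q .$$
So the states $\mathbf a(\epsilon)$, $\epsilon\in\mathcal E$, lie in different components of $\Gamma_q$. By Proposition 3.1, the classes are nonzero elements of different direct summands. They are therefore independent.

**Proof of (d) for $S_\epsilon$.** The graph $\Gamma_q$ is empty for $q>w_{\max}$, so $BN^{0,q}(J)=0$ in that range. By (B4), every surface in $B^4$ bounded by $J$ has Euler characteristic at most $w_{\max}=\chi(S_\epsilon)$.

**Proof of (e).** Write $\delta=\delta(\epsilon,\epsilon')$. For $n<\delta$, apply (c) with $u=(2X-H)^n$. By (B1) and (B3), no $n$-fold stabilizations of $S_\epsilon$ and $S_{\epsilon'}$ are isotopic. So $d(S_\epsilon,S_{\epsilon'})\ge\delta$.

For the converse, change $\mathbf a(\epsilon)$ into $\mathbf a(\epsilon')$ one block at a time, using the paths of Lemma 4.1(4). By (3), each surface $S_{\mathbf a}$ along the way has genus at most $g(S_\epsilon)+\delta$. By Lemma 4.2, consecutive surfaces are isotopic, or one is a stabilization of the other.

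Stabilize all of them to genus $g(S_\epsilon)+\delta$. By (T2), consecutive surfaces become isotopic in $B^4$. So $d(S_\epsilon,S_{\epsilon'})\le\delta$.

### 5.3. The disks

From now on, $T$, $G_{\mathbf a}$ and $\Sigma_{\mathbf a}$ denote these objects with $k$ full twists inserted in every box.

Write $B^4=B_0\cup(S^3\times[0,2])$, where $B_0$ is a smaller ball. The cobordism $Z$ will lie in a further collar $S^3\times[2,3]$. We construct all surfaces and smooth isotopies inside $E\times(0,3]$, and then apply $h\times\mathrm{id}$. Corners are smoothed throughout.

Let $\Omega=S^1\times[1,3]$, so that $O\times[1,3]=\{\frac12\}\times\Omega\subset D^2\times\Omega$. We modify this annulus using three cobordisms in $W\times[0,1]=D^2\times[0,1]^2$. The first is the product $T\times[0,1]$. The other two go from $I_*$ to $T$:
$$U_\pm=\big(I_*\times[0,\tfrac12]\big)\cup\big(G_{\mathbf a_\pm}\times\{\tfrac12\}\big)\cup\big(T\times[\tfrac12,1]\big).$$
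All three are connected and miss $\{0\}\times[0,1]^2$.

Let $U$ be one of these cobordisms, and let $\varphi\colon[0,1]^2\to\Omega$ be an embedded rectangle. To *insert $U$ along $\varphi$* is to replace $\{\frac12\}\times\varphi([0,1]^2)$ by $(\mathrm{id}\times\varphi)(U)$. The *ends* of the rectangle are the images of $[0,1]\times\{0\}$ and $[0,1]\times\{1\}$. An isotopy of disjoint rectangles induces an isotopy of the resulting surfaces.

Given $\epsilon$, pair up the intervals in the $i$-th group as follows:
$$\begin{aligned}\epsilon_i=+:&\qquad (I_{4i-3},I_{4i-2}),\quad (I_{4i-1},I_{4i});\\ \epsilon_i=-:&\qquad (I_{4i-3},I_{4i}),\quad (I_{4i-2},I_{4i-1}).\end{aligned}$$

Both pairings are noncrossing. So we can join the paired intervals in $S^1\times\{2\}$ by disjoint U-shaped rectangles in $(S^1\setminus I_0)\times(1,2]$. Paired intervals are parametrized in opposite directions, so both ends of each rectangle can be made to agree with the given parametrizations.

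Start with the standard disk $(\Delta\times\{1\})\cup(O\times[1,2])$, and insert $T\times[0,1]$ along each of these rectangles. Each insertion replaces a rectangle by a rectangle, so the result is a disk $D'_\epsilon$. Its boundary is $O$ with $T$ inserted over every $I_j$, $j\ge1$. This boundary is independent of $\epsilon$. Define
$$D_\epsilon=(h\times\mathrm{id})(D'_\epsilon).$$

**Lemma 5.3.** *$\pi_1(B^4\setminus D_\epsilon)\cong\mathbb Z$.*

*Proof.* Apply the isotopy of Lemma 4.3(1) to every slice of every inserted product $T\times[0,1]$. This carries $D'_\epsilon$ to the standard disk through properly embedded disks. The isotopy moves the boundary and leaves $E\times[0,2]$, but it shows that $\pi_1(B^4\setminus D'_\epsilon)\cong\mathbb Z$.

Now let $D$ be any surface in $B^4$ contained in $\operatorname{int}(E)\times(0,2]$. Its complement is the union of $(E\times[0,2])\setminus D$ and the contractible space
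$$B_0\cup\big(\overline{S^3\setminus E}\times[0,2]\big).$$
These two spaces meet in $(E\times\{0\})\cup(\partial E\times[0,2])$, which deformation retracts to $E\times\{0\}$. By van Kampen's theorem,
$$\pi_1(B^4\setminus D)\cong\pi_1\big((E\times[0,2])\setminus D\big)\big/\big\langle\!\big\langle\pi_1(E\times\{0\})\big\rangle\!\big\rangle .$$
The right side is unchanged when $D$ is replaced by $(h\times\mathrm{id})(D)$. ∎

Let $F'_\epsilon$ be obtained from $D'_\epsilon$ by attaching the $2g$ twisted extra bands over $I_0$ and pushing them slightly into the ball. Put
$$F_\epsilon=(h\times\mathrm{id})(F'_\epsilon),\qquad K=\partial F_\epsilon .$$

**Proof of (a).** By Lemma 5.3 and (T1), the disks $D_\epsilon$ are all topologically isotopic. The $F_\epsilon$ are obtained from them by attaching the same bands in a collar, so they are topologically isotopic too. Attaching bands only adds relations to the group of the complement, and its abelianization is still $\mathbb Z$. So the group is $\mathbb Z$.

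### 5.4. The cobordism

Define $Z'\subset E\times[2,3]$ by modifying $O\times[2,3]$ as follows.

* Over $I_0$, use the product cobordism on the part of $\partial F'_\epsilon$ lying there.
* For odd $j$, insert $T\times[0,1]$ along $I_j\times[2,3]$.
* For $j=4i-2$, insert $U_+$ along $I_j\times[2,\frac52]$, with its $T$ end at level $2$.
* For $j=4i$, insert $U_-$ in the same way.

This is a connected oriented cobordism, independent of $\epsilon$. Put $Z=(h\times\mathrm{id})(Z')$. It goes from $K$ to $J$.

**Proof of (b).** In $F'_\epsilon\cup Z'$, the rectangles join up into $2r$ disjoint long rectangles in $\Omega$. Each starts at level $3$ over an odd interval, descends to level $2$, follows a U-shaped rectangle, and stops at level $\frac52$ over the paired even interval.

The cobordism inserted along a long rectangle is $U_+$ or $U_-$, extended by a product. By the choice of pairing, the rectangle starting over $I_{4i-3}$ carries $U_{\epsilon_i}$, and the one starting over $I_{4i-1}$ carries $U_{-\epsilon_i}$.

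Retract each long rectangle along itself, fixing its end at level $3$, until it becomes $I_j\times[\frac52,3]$. The resulting surface consists of $\Delta$, the extra bands, and the surfaces $G_{\mathbf a_\pm}$ prescribed by $\mathbf a(\epsilon)$. These pieces lie at various levels and are joined by vertical cylinders. Their projections to $E$ have disjoint interiors, so we can move them vertically to a common level.

The result is the pushed-in Seifert surface $\Sigma_{\mathbf a(\epsilon)}$. The whole isotopy is rel boundary and takes place in $E\times(0,3]$. Applying $h\times\mathrm{id}$ proves (b).

**Proof of (c) and (d) for $F_\epsilon$.** By (b), (B1) and (B2),
$$Z_*\big(u\langle F_\epsilon\rangle\big)=\pm u'\langle S_\epsilon\rangle .$$
Here $u'$ is either $u$ or its image under the automorphism $X\mapsto H-X$, and it does not depend on $\epsilon$. For $\epsilon\in\mathcal E$ the classes on the right are independent by §5.2. Hence so are the classes $u\langle F_\epsilon\rangle$.

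If $K$ bounded a surface of genus less than $g$, its union with $Z$ would have smaller genus than $S_\epsilon$. This contradicts §5.2. The proof of Theorem 5.1 is complete. ∎

## 6. Proofs of the main theorems

**Proof of Theorem A.** Apply Theorem 5.1 with $2^r\ge N$ and all $d_i=n+2$, and choose $N$ of the surfaces $F_\epsilon$. By (d), $K$ has slice genus $g$.

By (a) and (T2), the stabilizations may be taken to be trivial and to lie in a common collar of the boundary. So the $j$-fold stabilizations are topologically isotopic for every $j$.

By (B3), their classes are $\pm(2X-H)^j\langle F_\epsilon\rangle$. For $j\le n$, apply (c) with
$$u=(X-H)(2X-H)^j .$$
This element is nonzero, since setting $X=0$ gives $\pm H^{j+1}$. So the classes of the stabilized surfaces are independent, even after multiplication by $X-H$. That multiplication factors through the reduced complex, so their images in reduced homology are independent as well.

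By (B1), no two of the stabilized surfaces are smoothly isotopic. ∎

**Proof of Theorem B.** We may assume that $|M|\ge2$. Index the coordinates in Theorem 5.1 by the pairs $(p,t)$ with $p\in M$ and $1\le t\le\operatorname{diam}M$, and set $d_{(p,t)}=t$. Take $g=0$. For $x\in M$, define $\epsilon(x)$ by
$$\epsilon(x)_{(p,t)}=+\quad\Longleftrightarrow\quad\rho(x,p)<t .$$

Let $x\ne y$. If $t>\rho(x,y)$, the ultrametric inequality shows that $\epsilon(x)$ and $\epsilon(y)$ agree in every coordinate $(p,t)$. They differ in the coordinate $(x,\rho(x,y))$. So $\delta(\epsilon(x),\epsilon(y))=\rho(x,y)$.

Put $S_x=S_{\epsilon(x)}$. These surfaces are topologically isotopic by (a) and (b). They realize the slice genus by (d), and they have the required distances by (e). ∎

**Proof of Theorem C.** Use the construction in the proof of Theorem A with $g=0$ and $N=3$. The knot $K$ bounds a disk whose complement has group $\mathbb Z$, so its Alexander polynomial is trivial.

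After inverting $H$, the homology of $K$ in bidegree $(0,1)$ is two-dimensional over $\Bbbk$. So some nontrivial $\Bbbk$-linear combination $\xi$ of the three disk classes is $H$-torsion. By (c),
$$(X-H)H^n\xi\ne0 .$$
Hence neither $\xi$ nor its image in reduced homology is killed by $H^n$.

Both complexes are finite complexes of free graded $\Bbbk[H]$-modules. Each therefore has a direct summand $\Bbbk[H]\xrightarrow{H^j}\Bbbk[H]$ with $j>n$. This summand gives a nonzero differential of bidegree $(1,2j)$ in the Bar-Natan spectral sequence.

Over $\mathbb Q$, the substitution $X'=X-H/2$ identifies $C(K)$ with the Lee complex over $\mathbb Q[t]$, extended along $t\mapsto H^2/4$; compare [Sc, §3]. So the Lee homology of $K$ has $t$-torsion of order greater than $n/2$. Its spectral sequence therefore has a nonzero differential of bidegree $(1,4j')$ for some $j'>n/2$. ∎
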